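\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\epsilon}

\title{High-Dimensional Euclidean Spanners Are Heavy,\\ Even with Steiner Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Har-Peled, Indyk and Sidiropoulos (SODA'13) showed that any $n$ points in Euclidean space of any dimension have a $t$-spanner of sparsity $\exp(O(\log n/t^2))$, up to logarithmic factors, and Filtser and Neiman achieved the same bound for lightness. For large stretch, comparable lower bounds were known only when all paths are limited to two hops. This left open whether longer paths or Steiner points can make the sparsity and lightness polylogarithmic at constant stretch.

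We show that they cannot. For every $1\le t\le d^{1/4-o(1)}$ we construct a subset of $\{0,1\}^d$ on which every Euclidean $t$-spanner has sparsity and lightness at least $\exp(d^{1-o(1)}/t^4)$, with no restriction on hops or Steiner points. For $n$ points the bound is $\exp((\log n)^{1-o(1)}/t^4)$, which has the form of the upper bound with $t^4$ in place of $t^2$. In particular, the stretch needed for polylogarithmic sparsity or lightness lies between $(\log n)^{1/4-o(1)}$ and $O(\sqrt{\log n})$. The result extends to $\ell_p$ for $1\le p\le 2$, with $t^{2p}$ in place of $t^4$.
\end{abstract}

\section{Introduction}

A \emph{$t$-spanner} of a finite set $P\subset\R^d$ is a graph on $P$, with edges weighted by their lengths, in which any two points are joined by a path of length at most $t$ times their distance. The number $t$ is the \emph{stretch}. The \emph{sparsity} of a spanner is its number of edges divided by $|P|-1$, and its \emph{lightness} is its weight divided by the weight of a minimum spanning tree (MST) of $P$. A \emph{Steiner} spanner may use vertices outside $P$.

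In constant dimension, stretch $1+\eps$ is possible with constant sparsity and lightness. Le and Solomon~\cite{LS19} determined how these constants depend on $\eps$, up to logarithmic factors, and found that Steiner points reduce the sparsity almost quadratically. They then obtained a similar saving in lightness for point sets of bounded spread~\cite{LS20}, and Bhore and T\'oth~\cite{BT22} proved the tight bound in the plane. All these bounds are exponential in $d$.

In high dimension one pays with a larger stretch. Using locality-sensitive hashing, Har-Peled, Indyk and Sidiropoulos~\cite{HIS13} constructed $O(t)$-spanners of sparsity $\tilde O(n^{1/t^2})$ for any $n$ points, where $\tilde O$ hides factors polylogarithmic in $n$. Filtser and Neiman~\cite{FN22} achieved lightness $\tilde O(n^{1/t^2})$ as well. Thus polylogarithmic sparsity and lightness are possible with stretch $O(\sqrt{\log n})$.

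Much less is known about lower bounds. Nearly quadratic size can be necessary for stretch below $\sqrt2$; see~\cite{AZ23}. For larger stretch, it is shown in~\cite{HIS13} that the cube $\{0,1\}^d$ needs $n^{1+\Omega(1/t^2)}$ edges \emph{if every path has at most two hops}. Krauthgamer and Petruschka~\cite{KP26} recently extended that bound to Steiner spanners. They also showed that the cube cannot take us further: it has a three-hop spanner of constant stretch with $O(n\log\log n)$ edges. To our knowledge, it was consistent with all published results that every Euclidean point set has a constant-stretch spanner of polylogarithmic sparsity and lightness. For networks with Steiner points, Azzam and Schul~\cite{AS12} conjectured that stretch and lightness can both be bounded independently of the dimension.

\subsection{Our Contribution}

We prove lower bounds without any restriction on the number of hops. The Steiner vertices need not even lie in Euclidean space: from now on, a \emph{Steiner $t$-spanner} of $P$ is any finite weighted graph $H$ with $P\subseteq V(H)$ and $\|p-p'\|\le d_H(p,p')\le t\|p-p'\|$ for all $p,p'\in P$. Ordinary spanners are a special case. For a sufficiently large absolute constant $C$, write
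\[
d^*=d\big/2^{C(\log d)^{3/4}\log\log d}=d^{1-o(1)}.
\]

\begin{theorem}\label{thm:main}
For every sufficiently large $d$ and every $1\le t\le (d^*)^{1/4}$, there is a set $P\subseteq\{0,1\}^d$ such that every Steiner $t$-spanner of $P$ in the Euclidean metric has sparsity and lightness at least $2^{d^*/t^4}$.
\end{theorem}

The spread of $P$ is at most $\sqrt d$, so the bound holds in the bounded-spread setting of~\cite{LS20}. It also shows that polygonal networks cannot achieve the dimension-free constants conjectured in~\cite{AS12}. Our second theorem states the bound in terms of the number of points.

\begin{theorem}\label{thm:n}
For every sufficiently large $n$ and every $1\le t\le(\log n)^{1/4-o(1)}$, there are $n$ points in $\R^{O(\log n)}$ on which every Steiner $t$-spanner has sparsity and lightness at least $\exp\big((\log n)^{1-o(1)}/t^4\big)$.
\end{theorem}

Hence polylogarithmic sparsity or lightness forces stretch $(\log n)^{1/4-o(1)}$, essentially the square root of the upper bound. Moreover, when $\exp((\log\log n)^{0.8})\le t\le(\log n)^{1/4-o(1)}$, the number of edges must be at least $n^{1+t^{-4-o(1)}}$, against the upper bound $n^{1+O(t^{-2})}$.

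Two gaps remain. We do not determine whether the right power of $t$ is $2$, $4$ or something in between. Also, because of the $o(1)$ term, our bound for constant $t$ falls short of $n^{1+\Omega(1)}$ edges, so it does not settle the question of~\cite{KP26} whether $n^{1+o(1)}$ edges suffice for constant stretch.

\subsubsection*{Other norms}

Finite Euclidean sets embed isometrically in every $\ell_p$, so the bound of Theorem~\ref{thm:n} holds there too. For $p<2$ we get more.

\begin{theorem}\label{thm:lp}
For $1\le p\le2$, Theorems~\ref{thm:main} and~\ref{thm:n} hold in the $\ell_p$ metric, with $t^{2p}$ in place of $t^4$ and the exponent $1/(2p)$ in place of $1/4$.
\end{theorem}

\subsection{Proof Overview}

\subsubsection{A graph of high girth in the cube}

We place a graph $\Gamma$ of large degree $D$ in the Hamming cube so that its edges are short, and so that any two points within $g=\Theta(t^2)$ edge lengths in Hamming distance are joined by a path shorter than a third of the girth. Every short spanner edge then stands for a unique short path of $\Gamma$. Counting dimensions shows that a spanner needs almost as many edges as $\Gamma$ has. This step is in the spirit of Rabinovich and Raz~\cite{RR98}.

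If the dimension is unlimited, such graphs are known. Take a graph $B$ of high girth, and map each walk from a fixed vertex to the set of edges that it uses an odd number of times. This is the homology cover used by Arzhantseva, Guentner and \v Spakula~\cite{AGS12} and by Ostrovskii~\cite{Ost12}. It has one coordinate per edge of $B$, hence $D^{\Omega(g)}$ coordinates. Our task is to bring this down to $(g^2\log D)^{1+o(1)}$.

\subsubsection{Reducing the dimension}

We apply a linear map $\phi$ over $\F_2$ that sends single edges to short vectors, and whose image contains no short vectors other than the images of small sets of edges. A random sparse map fails, because its image is the whole space. What we need is a form of locally testable code. The link between such codes and $\ell_1$ embeddings is due to Gopalan, Vadhan and Zhou~\cite{GVZ14}; see also Barak et al.~\cite{BGH15}. Our code must have nearly optimal redundancy, and it must preserve the endpoints of walks.

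We build $\phi$ in two stages, as in the composition of probabilistically checkable proofs~\cite{AS98}. First, each edge of $B$ is described by a few multivariate polynomials, and we replace it by the list of their restrictions to axis-parallel planes. An edge thus becomes a set of about $g\log D$ short strings. A walk of length $g$ becomes a set of about $g^2\log D$ strings, drawn from a universe that is still too large. Second, we compress sets of this size into almost the same number of coordinates, while retaining the ability to check that the restrictions are consistent. Overheads polynomial in the length of a string are now affordable, which is the purpose of the first stage.

Both stages rest on one gluing lemma, which recovers a sparse vector from its projections. Its proof combines lossless expanders~\cite{GUV09}, the view of consistent lists as near-covers of a complex~\cite{DM22,GK23}, and an argument from the testing of tensor codes~\cite{BS06,Vid15}.

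\section{Preliminaries}

Logarithms are in base $2$. Throughout the proofs, $L$ is a sufficiently large integer and $\eps=1/L$. A quantity is \emph{mild} if it is at most $2^{O(L^{3/4}\log L)}$, with an absolute implied constant.

A \emph{vector on} a finite set $\Omega$ is an element $z\in\F_2^\Omega$. We identify it with its support and call $|z|$ its \emph{weight}. A map $f:\Omega\to\Omega'$ induces a linear \emph{pushforward} $f_*$: the vector $f_*z$ consists of the elements with an odd number of preimages in $z$. Note that $|f_*z|\le|z|$. If $z$ is a vector on the edges of a graph, $\partial z$ is its set of vertices of odd degree.

A family $(f_i)_{i\in I}$ of maps on $\Omega$ has \emph{loss} $\delta$ if $\E_i|f_i(A)|\ge(1-\delta)|A|$ for every $A\subseteq\Omega$ with $|A|\le2^L$. Here and below, indices are chosen uniformly at random.

\begin{observation}\label{obs:loss}
Let $(f_i)$ have loss $\delta$ and let $|z|\le 2^L$. On average, at most $2\delta|z|$ elements of $z$ share their image with another element of $z$. Hence $\E_i|f_{i*}z|\ge(1-2\delta)|z|$. If $\delta<1/2$ and all $f_{i*}z$ vanish, then $z=0$.
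\end{observation}

In particular, two distinct elements collide with probability at most $2\delta$. Losses add under composition of families. If $N_i\subseteq V_0\subseteq W$ are vector spaces and the maps $V_0\to V_0/N_i$ have loss $\delta$, then so do the maps $W\to W/N_i$, as we can treat each coset of $V_0$ separately.

We use one result as a black box. Let $Q$ be an irreducible polynomial of degree $s$ over $\F_q$. For a polynomial $f$ of degree less than $s$ and $\xi\in\F_q$, let $\theta_\xi(f)=\big((f^{h^j}\bmod Q)(\xi)\big)_{0\le j<m}$. Guruswami, Umans and Vadhan~\cite[Theorem 3.3]{GUV09} prove that
$\sum_\xi|\theta_\xi(A)|\ge(q-(s-1)(h-1)m)|A|$ whenever $|A|\le h^m$. When $q$ and $h$ are powers of two, these maps are $\F_2$-linear, as noted in~\cite{Che10}. Taking $h=2^u$ and $m=\lceil L/u\rceil$, and restricting to binary coefficients, gives the following.

\begin{lemma}\label{lm:guv}
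For all integers $s,u\ge1$ and every power of two $q$, there is a family of $q$ linear maps $\F_2^s\to\F_2^{\lceil L/u\rceil\log q}$ with loss $s2^uL/q$.
\end{lemma}

The next lemma lets a small family act on long inputs.

\begin{lemma}\label{lm:inter}
If $(f_i)$ has loss $\delta$ on $\Omega$, then for every $c$, the maps that apply $f_i$ to each coordinate of $\Omega^c$ have loss $2L\delta$.
\end{lemma}

\begin{proof}
We show by induction on $c$ that $|A|-\E_i|f_i(A)|\le2\delta|A|\log|A|$ for every nonempty $A\subseteq\Omega^c$ of size at most $2^L$. The case $c=0$ is trivial. Partition $A$ by the first coordinate into classes of sizes $m_1\ge m_2\ge\cdots$. Call a class \emph{lost} if its first coordinate collides with that of an earlier class. The expected number of lost classes among the first $j$ is $0$ for $j=1$, and at most $\delta j\le2\delta(j-1)$ for $j\ge2$. Summing by parts, the lost classes have expected total size at most $2\delta\sum_{j\ge2}m_j$. The other classes have disjoint images. By induction,
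\[
|A|-\E_i|f_i(A)|\le 2\delta\Big(m_1\log m_1+\sum_{j\ge2}m_j\log(2m_j)\Big)\le2\delta|A|\log|A|,
\]
since $2m_j\le|A|$ for $j\ge2$.
\end{proof}

\section{The Lower Bounds}

Most of the paper is devoted to the following lemma.

\begin{lemma}\label{lm:main}
There is a mild $\Lambda=\Lambda(L)$ with the following property. Let $g,\lambda\ge1$ satisfy $g^2\lambda\le2^L/\Lambda$. Then there are integers $\rho,\gamma\ge1$ and a connected regular graph $\Gamma$ of degree at least $2^\lambda$, whose vertices are points of a Hamming cube of dimension at most $2^L\Lambda$, such that:
\begin{enumerate}
\item[(1)] adjacent vertices are at Hamming distance at most $\rho$;
\item[(2)] vertices at Hamming distance at most $g\rho$ are at distance at most $\gamma$ in $\Gamma$;
\item[(3)] the girth of $\Gamma$ is greater than $3\gamma$.
\end{enumerate}
\end{lemma}

We first derive the three theorems from it.

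\begin{lemma}\label{lm:rank}
Let $t\ge1$, and let $\Gamma$ be a graph of girth greater than $3\gamma$ on an $n$-point metric space $P$. Suppose that its edges have length at most $1$, and that any two points at distance at most $5t$ are joined by a path of at most $\gamma$ edges. Put $\mu=|E(\Gamma)|-n$. Then every Steiner $t$-spanner $H$ of $P$ has at least $\mu$ edges and weight at least $\mu t/(1+\ln n)$.
\end{lemma}

\begin{proof}
Call two points of $P$ \emph{close} if their distance is at most $5t$. For close $x,y$, let $c(x,y)\in\F_2^{E(\Gamma)}$ be the unique path of at most $\gamma$ edges between them. If $x,y,z$ are pairwise close, then $c(x,y)+c(y,z)+c(z,x)$ has even degrees and at most $3\gamma$ edges, so it is zero.

Let $U$ be the set of vertices of $H$ within distance $t$ of $P$ in $H$. Let $\pi:U\to P$ be any map with $d_H(u,\pi(u))\le2t$. An edge $uu'$ of $H[U]$ is \emph{cut} if $\pi(u)\ne\pi(u')$. For $pp'\in E(\Gamma)$, take a path $p=u_0,\dots,u_j=p'$ of length at most $t$ in $H$. The points $p,p',\pi(u_0),\dots,\pi(u_j)$ are pairwise close, so
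\[
c(p,p')=c(p,\pi(p))+\sum_{i<j}c(\pi(u_i),\pi(u_{i+1}))+c(p',\pi(p')).
\]
As $pp'$ varies, the left-hand side runs through the standard basis of $\F_2^{E(\Gamma)}$. This space is therefore spanned by $n$ vectors together with at most one vector per cut edge. So at least $\mu$ edges are cut, which gives the bound on the size.

To bound the weight, we choose $\pi$ by the random partition of Calinescu, Karloff and Rabani~\cite{CKR04}. Pick $R\in[t,2t]$ and an ordering of $P$ independently and uniformly. Let $\pi(u)$ be the first point within distance $R$ of $u$ in $H$. Fix an edge $uu'$ and rank the points of $P$ by their distance in $H$ from $\{u,u'\}$. If the edge is cut, let $x$ be the earlier of $\pi(u)$ and $\pi(u')$. Then $R$ lies between $d_H(x,u)$ and $d_H(x,u')$, and $x$ precedes all points of smaller rank. For the point of rank $j$, this has probability at most $w(uu')/(tj)$. Summing over $j$ and over the edges gives $\mu\le w(H)(1+\ln n)/t$.
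\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may take $\Lambda=2^{C_0L^{3/4}\log L}$ for a constant $C_0$. Let $L$ be the largest integer with $2^L\Lambda\le d$. Set $g=25t^2$ and $\lambda=2^L/(\Lambda g^2)$. If $C$ is large enough, then $\lambda\ge10(\log d)\,d^*/t^4\ge1$.

Let $P$ be the vertex set of the graph of Lemma~\ref{lm:main}, and let $D\ge2^\lambda$ be its degree. Euclidean distance in the cube is the square root of Hamming distance. So, with $\sqrt\rho$ as the unit of length, Lemma~\ref{lm:rank} applies with $\mu=(D/2-1)|P|$. The MST has weight less than $|P|$ because $\Gamma$ is connected, and $|P|\le2^d$. Hence the sparsity and the lightness are both at least $(D/2-1)/(1+d)\ge2^{d^*/t^4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:n}]
Take the set $P$ above for $d=\lfloor\log n\rfloor$. Place $\lfloor n/|P|\rfloor$ translates of it along a new axis, $6t$ units apart, and put the remaining points within one unit of an existing point. The translates contain at least $n/2$ points, and the MST has weight $O(tn)$. A Steiner spanner of the whole set is also one for the union of the translates. Applying Lemma~\ref{lm:rank} to the disjoint copies of $\Gamma$ gives sparsity $\Omega(D)$ and lightness $\Omega(D/\log n)$.
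\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
The $\ell_p$ distance in the cube is the $p$-th root of Hamming distance. Repeat the two proofs with $g=(5t)^p$ and the unit $\rho^{1/p}$.
\end{proof}

\section{Gluing Sparse Vectors}

Let $I_1,I_2,I_3$ be disjoint nonempty finite sets of indices, called \emph{classes}. A \emph{face} is a set with at most one index from each class. We write $ij$ for $\{i,j\}$, and so on.

\begin{definition}[Restriction system]
A \emph{restriction system} consists of a finite set $V_S$ for each face $S$, and maps $V_S\to V_{S'}$, $x\mapsto x|_{S'}$, for $S\subseteq S'$, which are compatible with composition and satisfy the following.
\begin{enumerate}
\item[(R1)] For every face $S$ and every class $I_a$ disjoint from $S$, the family $(V_S\to V_{S\cup\{i\}})_{i\in I_a}$ has loss $\eps$.
\item[(R2)] Suppose that $u_i\in V_i$ is given for at least $3/4$ of the indices $i$ in each class, and that any two given elements from different classes \emph{agree}, meaning $u_i|_{ij}=u_j|_{ij}$. Then some $x\in V_\emptyset$ satisfies $x|_i=u_i$ for all these $i$.
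\end{enumerate}
\end{definition}

For a vector $z$, the notation $z|_S$ means its pushforward.

\begin{lemma}[Gluing]\label{lm:glue}
In a restriction system, let $z_i$ be a vector on $V_i$ of weight at most $r\le2^L/3$, for every index $i$. Suppose that $z_i|_{ij}=z_j|_{ij}$ whenever $i$ and $j$ are in different classes. Then there is a vector $z$ on $V_\emptyset$ with $|z|\le2r$ and $z|_i=z_i$ for all $i$.
\end{lemma}

We recover $z$ one element at a time.

\begin{claim}\label{clm:one}
Suppose that the vectors $z_i$ are consistent as above, have weight at most $2^L$, and are not all zero. Then some $x\in V_\emptyset$ satisfies $x|_i\in z_i$ for at least $3/4$ of the indices $i$ in each class.
\end{claim}

\begin{proof}
The letters $i,j,k$ denote indices in $I_1,I_2,I_3$. By consistency, every nonempty face $S$ carries a well-defined vector $z_S$. Let $m$ be the largest weight of the given vectors. By symmetry, assume that it is attained at $i^*\in I_1$. By (R1) and Observation~\ref{obs:loss},
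\[
\E|z_{ijk}|\ge(1-2\eps)^2\,\E|z_j|\ge(1-2\eps)^2\,\E|z_{i^*j}|\ge(1-6\eps)m.
\]
Each element of $z_{ijk}$ has a preimage in each of $z_i,z_j,z_k$. If all three preimages are unique, we say that they form a \emph{triangle} over $ijk$. At most $m-|z_{ijk}|$ elements of $z_{ijk}$ have several preimages in $z_i$, and likewise for $z_j$ and $z_k$. So there are at least $m-4(m-|z_{ijk}|)$ triangles over $ijk$, which is at least $(1-24\eps)m$ on average. These triangles are disjoint.

Call $u\in z_i$ and $u'\in z_j$ \emph{partners} if $u|_{ij}=u'|_{ij}$ and no other element of $z_i$ or $z_j$ has this restriction. Define partners in the same way for the other pairs of classes. The members of a triangle $(u,u',u'')$ are pairwise partners. Indeed, $u|_{ij}$ has only one preimage in $z_i$, so it belongs to $z_{ij}$. It therefore has a preimage in $z_j$, which can only be $u'$.

Pad each of the given vectors to a set of size $m$ with dummy elements. For each two indices $l,l'$ in different classes, extend the partner relation to a bijection $\sigma_{ll'}$ from the padded $z_l$ to the padded $z_{l'}$, with $\sigma_{l'l}=\sigma_{ll'}^{-1}$. Choose $i_0,j_0$ and an element $u$ of the padded $z_{i_0}$ at random, and set
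\[
u_l=\sigma_{i_0l}(u)\quad(l\in I_2\cup I_3),\qquad u_l=\sigma_{j_0l}(u_{j_0})\quad(l\in I_1).
\]
Given the indices, each $u_l$ is uniform in its padded set. So for random $i,j,k$, each of the following events fails with probability at most $24\eps$:
\begin{enumerate}
\item[(a)] $u$ is in a triangle over $i_0j_0k$;
\item[(b)] $u$ is in a triangle over $i_0jk$;
\item[(c)] $u_{j_0}$ is in a triangle over $ij_0k$;
\item[(d)] $u_k$ is in a triangle over $ijk$.
\end{enumerate}
Suppose that all four hold. By (a) and (b), $u_k$ is a partner of $u_{j_0}$ and of $u_j$. The triangle in (c) is then $(u_i,u_{j_0},u_k)$, so $u_k$ is a partner of $u_i$. Hence the triangle in (d) is $(u_i,u_j,u_k)$. We can therefore fix $i_0,j_0,u$ so that $(u_i,u_j,u_k)$ is a triangle for all but a $96\eps$ fraction of the triples.

Call an index \emph{good} if this fails for at most a quarter of the triples that contain it. In each class, the fraction of good indices is at least $1-384\eps\ge3/4$. If $l$ is good, then $u_l$ is not a dummy. Let $j$ and $k$ be good. For at least half of the indices $i$, the element $u_i$ is not a dummy and agrees with both $u_j$ and $u_k$. For these $i$, the elements $u_j|_{jk}$ and $u_k|_{jk}$ have the same restriction to $V_{ijk}$. As $2\eps<1/2$, (R1) implies that they are equal. The same argument applies to the other pairs of classes, and (R2) provides $x$.
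\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:glue}]
While some $z_i$ is nonzero, take $x$ from Claim~\ref{clm:one} and add $x|_i$ to $z_i$ for every index $i$. Each step lowers the average weight over $I_1$ by at least $1/2$, and raises any single weight by at most $1$. So there are at most $2r$ steps, and all weights stay at most $3r\le2^L$. Let $z$ be the sum of the chosen elements.
\end{proof}

\section{A Graph of High Girth in the Cube}

In this section we prove Lemma~\ref{lm:main}. We rely on the following lemma, whose proof is in Section~\ref{sec:compress}.

\begin{lemma}[Compression]\label{lm:compress}
For every constant $C_1$ there is a mild integer $M=M(L)$ with the following property. Let $\Omega$ be the set of binary strings of some fixed length. Let $f_1,\dots,f_\Delta:\Omega\to\Omega$ be computed together by a circuit of fan-in two with at most $2^{C_1\sqrt L\log L}$ wires, counting inputs and outputs, and put $T=\sum_c f_{c*}$. Then there are maps $\eta_1,\dots,\eta_M$ from $\Omega$ to sets of size at most $2^LM$ such that the following holds. If a vector $\zeta$ on $\Omega$ satisfies $|T\zeta|\le2^{L-1}$ and $|\eta_{j*}\zeta|\le r\le2^L/M$ for all $j$, then some vector $y$ on $\Omega$ satisfies
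\[
|y|\le Mr,\qquad Ty=T\zeta,\qquad \eta_{j*}y=\eta_{j*}\zeta\ \text{ for all }j.
\]
\end{lemma}

Let $h=2^{\lceil\sqrt L\rceil}$, let $q$ be the least power of two with $q\ge16hL^3$, and write $\F=\F_q$. The construction has two further parameters, which we choose at the end: $\ell=h^v$ with $3\le v\le\sqrt L$, and a power $\kappa\le\ell$ of $h$.

\subsection{The base graph}

For a polynomial $a$, let
\[
G_a=\begin{pmatrix}a\\1\end{pmatrix}\begin{pmatrix}1&a\end{pmatrix}=\begin{pmatrix}a&a^2\\1&a\end{pmatrix}.
\]
In characteristic two, $G_a^2=0$. The graph $B$ is bipartite, and each side is a copy of the set of $2\times2$ matrices over $\F[Y]/(Y^\ell)$. For every left vertex $X$ and every $a\in\F[Y]$ of degree less than $\kappa$, there is an edge labeled $a$ from $X$ to the right vertex $X'=X+G_a+YXG_a$. Equivalently,
\[
I+YX'\equiv(I+YX)(I+YG_a)\pmod{Y^{\ell+1}}.
\]
We bound the girth by the method of Margulis~\cite{Mar82}.

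\begin{claim}\label{clm:girth}
$B$ is $q^\kappa$-regular and has girth greater than $\ell/\kappa$.
\end{claim}

\begin{proof}
The matrix $I+YG_a$ is its own inverse, so every vertex has exactly one edge with each label. Since $I+YX$ is invertible, a cycle with labels $a_1,\dots,a_j$ gives $\prod_i(I+YG_{a_i})\equiv I\pmod{Y^{\ell+1}}$, where consecutive labels differ. Over $\F[Y]$, the lower left entry of this product is
\[
\sum_{r\ge1}\ \sum_{i_1<\dots<i_r}Y^r(a_{i_1}+a_{i_2})\cdots(a_{i_{r-1}}+a_{i_r}).
\]
For $i<i'$, the degree of $a_i+a_{i'}$ is at most the sum of the degrees of $a_i+a_{i+1},\dots,a_{i'-1}+a_{i'}$. So the term with $r=j$ has strictly larger degree than all other terms. The entry is therefore nonzero, and its degree is at most $j\kappa$. Thus $j\kappa>\ell$.
\end{proof}

Next we describe the edges by polynomials of low degree in $v$ variables. Call a polynomial in $\F[Y_1,\dots,Y_v]$ \emph{reduced} if it has degree less than $h$ in each variable. The substitution $Y_i\mapsto Y^{h^{i-1}}$ identifies the reduced polynomials with $\F[Y]/(Y^\ell)$. It sends $Y_i^h+Y_{i+1}$ to zero, where $Y_{v+1}=0$. Let $\V$ be the space of tuples $(a,X,X',R_1,\dots,R_v)$ in which:
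\begin{itemize}
\item $a$ is a reduced polynomial in the first $\log_h\kappa$ variables;
\item $X$ and $X'$ are $2\times2$ matrices with reduced entries;
\item $R_i$ is a $2\times2$ matrix whose entries have degree less than $h$ in each of $Y_1,\dots,Y_{i-1}$, and less than $4h$ in each other variable.
\end{itemize}

\begin{claim}\label{clm:names}
The edges of $B$ correspond bijectively to the tuples in $\V$ that satisfy
\begin{equation}\label{eq:edge}
X+G_a+Y_1XG_a=X'+\sum_{i=1}^v(Y_i^h+Y_{i+1})R_i .
\end{equation}
\end{claim}

\begin{proof}
The substitution turns a solution of~\eqref{eq:edge} into an edge. Conversely, fix $X$ and $a$. The left-hand side has degree at most $3h$ in each variable. Divide it by $Y_i^h+Y_{i+1}$, as a polynomial in $Y_i$, for $i=1,\dots,v$ in turn, each time continuing with the remainder. Step $i$ raises the degree in $Y_{i+1}$ by at most $3$, so all degrees stay below $4h$. This yields $R_1,\dots,R_v$ and $X'$ of the required form.

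For uniqueness, suppose that the right-hand side is zero. All its terms other than $(Y_1^h+Y_2)R_1$ have degree less than $h$ in $Y_1$, so $R_1=0$. In the same way $R_2=\dots=R_v=0$, and then $X'=0$.
\end{proof}

From now on we regard $E(B)$ as a subset of $\V$.

\subsection{Restrictions to planes}

Let $U$ be the space of univariate polynomials over $\F$ of degree less than $4h$. Lemma~\ref{lm:guv}, with $s=4h$ and $u=1$, gives $q$ binary matrices with loss $1/(2L^2)$. Index them by $\xi\in\F$. Let $\tau_\xi:U\to\F^b$, where $b=1+L\log q\le L^2$, be the $\F$-linear map whose first coordinate is the value at $\xi$, and whose other coordinates apply the matrix indexed by $\xi$ to the coefficient vector. For any finite-dimensional $\F$-space $W$, the space $U\otimes_\F W=\F_2^{4h}\otimes_{\F_2}W$ is a direct sum of copies of $\F_2^{4h}$, on each of which the binary matrices act separately. By Lemma~\ref{lm:inter},
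\begin{equation}\label{eq:tau}
\text{the family }(\tau_\xi\otimes\mathrm{id}_W)_{\xi\in\F}\text{ has loss }\eps.
\end{equation}

The space $\V$ is a direct sum of $O(v)$ spaces of the form $U_1\otimes\dots\otimes U_v$ with $U_i\subseteq U$, one for each polynomial in the tuple. A \emph{pattern} is a word $\alpha\in(\F\cup\{*\})^v$, viewed as an axis-parallel flat in $\F^v$. \emph{Points}, \emph{lines} and \emph{planes} are the patterns with zero, one and two stars. Let $\V_\alpha$ be obtained from $\V$ by replacing the $i$-th factor of each summand by $\F^b$ whenever $\alpha_i\ne*$. For $\beta\subseteq\alpha$, we restrict from $\V_\alpha$ to $\V_\beta$ by applying $\tau_{\beta_i}$ in every newly fixed position $i$.

There are $k=\binom v2q^{v-2}$ planes. By~\eqref{eq:tau}, the restrictions from $\V_\alpha$ to all the planes in $\alpha$ have loss $v\eps\le1/\sqrt L$. So do the restrictions to all its points.

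\begin{claim}\label{clm:planes}
For each plane $\beta$, let $y_\beta$ be a vector on $\V_\beta$ of weight at most $r\le2^{L-v}$. Suppose that any two planes that meet in a line have the same restriction to that line. Then there is a vector $z$ on $\V$ with $|z|\le2^{v-2}r$ and $z|_\beta=y_\beta$ for all planes $\beta$.
\end{claim}

\begin{proof}
For every pattern $\alpha$ with $m\ge2$ stars, we find a vector $z_\alpha$ on $\V_\alpha$ of weight at most $2^{m-2}r$ that restricts to $y_\beta$ on every plane $\beta\subseteq\alpha$. We use induction on $m$; the case $m=2$ is given. For $m\ge3$, choose three star positions. Fixing these positions defines three classes of indices, each a copy of $\F$. We check that this is a restriction system. Condition (R1) follows from~\eqref{eq:tau}.

For (R2), let the elements $u_i$ be given on $J_1,J_2,J_3\subseteq\F$. Work in one summand, written $U_1\otimes U_2\otimes W$, where $U_1,U_2$ are the factors in the first two chosen positions. Since $|J_1|,|J_2|\ge4h$, the maps $\tau_\xi$ for $\xi\in J_a$ together embed $U_a$ in $\hat U_a=(\F^b)^{J_a}$, for $a=1,2$. The elements given on $J_1$ form a tensor in $\hat U_1\otimes U_2\otimes W$, and those given on $J_2$ form a tensor in $U_1\otimes\hat U_2\otimes W$. Agreement says that these two tensors are equal. So they lie in the intersection $U_1\otimes U_2\otimes W$, which defines $x$. For $l\in J_3$, the elements $u_l$ and $x|_l$ have the same restrictions along $J_1$, so they are equal too.

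The vectors on the facets of $\alpha$ are consistent. For $m=3$ this is the hypothesis. For $m>3$, two facets give vectors on their intersection that have the same restrictions to all planes in it, so these vectors are equal by Observation~\ref{obs:loss}. Lemma~\ref{lm:glue} now gives $z_\alpha$. Every plane in $\alpha$ fixes one of the three chosen positions, and hence lies in one of the glued facets. So $z_\alpha$ has the required restrictions.
\end{proof}

For a point $\xi\in\F^v$ and $x\in\V$, certain coordinates of $x|_\xi$ are the values at $\xi$ of the polynomials in $x$. Say that an element of $\V_\xi$ \emph{passes} if these coordinates satisfy~\eqref{eq:edge} at $\xi$. An \emph{atom} is a pair $(\alpha,u)$, where $\alpha$ is a plane, $u\in\V_\alpha$, and $u|_\xi$ passes for every point $\xi\in\alpha$. Encode the atoms as distinct binary strings of a common length, and let $\Omega$ be the set of all strings of that length. Define a linear map $\psi$ from vectors on $E(B)$ to vectors on $\Omega$ by
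\[
\psi(e)=\sum_{\text{planes }\alpha}(\alpha,e|_\alpha).
\]

We also define a linear map $T$ that records the conditions to be checked. A string $\omega$ that is not an atom is sent to the single term $(\mathsf{bad},\omega)$. An atom $(\alpha,u)$ is sent to the sum of the following terms:
\begin{itemize}
\item $(\mathsf{line},\{\alpha,\alpha'\},u|_{\alpha\cap\alpha'})$, for each plane $\alpha'$ that meets $\alpha$ in a line;
\item $(\mathsf{left},\alpha,u_X)$ and $(\mathsf{right},\alpha,u_{X'})$, where $u_X$ and $u_{X'}$ are the parts of $u$ in the summands for $X$ and $X'$.
\end{itemize}
We encode these terms as strings in $\Omega$ too, and pad all the lists of terms to the same length with one dummy string.

An element of $\V_\alpha$, for a plane $\alpha$, consists of $O(vh^2b^{v-2})$ field elements, and each list has $O(qv)$ terms. Given a table of the maps $\tau_\xi$, testing whether a string is an atom and listing its terms take time polynomial in these quantities. So $T$ is given by a circuit with $2^{O(\sqrt L\log L)}$ wires, uniformly in $v$ and $\kappa$. We fix the corresponding $M$ from Lemma~\ref{lm:compress}. It depends only on $L$.

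In $T\psi(z)$ there are no $\mathsf{bad}$ terms, and the $\mathsf{line}$ terms cancel in pairs. Apart from the dummy, what remains is the list of restrictions of the two sides of $\partial z$ to all planes. In particular,
\begin{equation}\label{eq:T}
|T\psi(z)|\le k|\partial z|+1 .
\end{equation}

\begin{claim}\label{clm:decode}
Let $z$ be a vector on $E(B)$ with $|\partial z|\le2$. Let $y$ be a vector on $\Omega$ with $Ty=T\psi(z)$ and $|y|\le2^{L-v}$. Then $y=\psi(z')$ for a vector $z'$ on $E(B)$ with $|z'|\le2|y|/k$ and $\partial z'=\partial z$.
\end{claim}

\begin{proof}
As $Ty$ has no $\mathsf{bad}$ terms, $y$ consists of atoms. It splits into vectors $y_\alpha$ on $\V_\alpha$, one for each plane. As $Ty$ has no $\mathsf{line}$ terms, Claim~\ref{clm:planes} applies. It gives a vector $z'$ on $\V$ with $|z'|\le2^{L-2}$ and $z'|_\alpha=y_\alpha$ for all planes. By Observation~\ref{obs:loss}, $|y|\ge k(1-2v\eps)|z'|\ge k|z'|/2$.

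Let $A$ be the set of tuples in $z'$ that violate~\eqref{eq:edge}, and suppose that $A\ne\emptyset$. Choose a random point $\xi$. Equation~\eqref{eq:edge} has total degree at most $5hv$. By the Schwartz--Zippel lemma, each member of $A$ passes at $\xi$ with probability at most $5hv/q$. On average, at most $2v\eps|A|$ members share their restriction to $\xi$ with another member. Since $5hv/q+2v\eps<1$, there are $\xi$ and $x\in A$ such that $x|_\xi$ does not pass and is the restriction of no other member of $A$. The tuples of $z'$ outside $A$ pass, so none of them has this restriction either. For a plane $\alpha\ni\xi$, it follows that $x|_\alpha\in y_\alpha$, although $(\alpha,x|_\alpha)$ is not an atom. This contradiction shows that $z'$ is a vector on $E(B)$, and $y=\psi(z')$.

Finally, $T\psi(z+z')=0$, so each side of $\partial(z+z')$ restricts to zero on every plane. Its weight is at most $2+2|z'|\le2^L$, so it is zero by Observation~\ref{obs:loss}.
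\end{proof}

\subsection{Completing the construction}

\begin{proof}[Proof of Lemma~\ref{lm:main}]
Set $\gamma=\lceil2M^2g\rceil$. Let $\kappa$ be the least power of $h$ with $\kappa\ge\lambda$, and let $v\ge3$ be least with $\ell=h^v\ge3\gamma\kappa$. Then $\ell/(g\lambda)$ is mild. For a large enough mild $\Lambda$, the hypothesis $g^2\lambda\le2^L/\Lambda$ gives $\ell\le2^L$, and hence $v\le\sqrt L$. Now $k\le L(32L^3)^{\sqrt L}\ell$, so $k/(g\lambda)$ is mild as well. After enlarging $\Lambda$, we have $\Lambda\ge M^2$ and
\begin{equation}\label{eq:room}
M^2gk\le2^{L-v}.
\end{equation}
By Claim~\ref{clm:girth}, $B$ has degree at least $2^\lambda$ and girth greater than $3\gamma$.

Take the maps $\eta_j$ from Lemma~\ref{lm:compress}, and define
\[
\phi(z)=\big(\eta_{1*}\psi(z),\dots,\eta_{M*}\psi(z)\big),\qquad\rho=Mk.
\]
The linear map $\phi$ has at most $2^LM^2$ coordinates, and $|\phi(e)|\le\rho$ for every edge $e$.

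Suppose that $|\partial z|\le2$ and $|\phi(z)|\le g\rho$. By~\eqref{eq:T} and~\eqref{eq:room}, Lemma~\ref{lm:compress} applies to $\zeta=\psi(z)$ with $r=|\phi(z)|$. Claim~\ref{clm:decode} then applies to the resulting $y$. We obtain a vector $z'$ on $E(B)$ with
\begin{equation}\label{eq:sound}
\phi(z')=\phi(z),\qquad\partial z'=\partial z,\qquad|z'|\le2M|\phi(z)|/k\le\gamma .
\end{equation}

Fix a vertex $o$ of $B$. Let $P$ be the set of all points $\phi(z)$, where $z$ is the sum of the edges of a walk that starts at $o$. If two walks give the same point, then~\eqref{eq:sound} for their sum gives $z'=0$, so they end at the same vertex. Thus each $p\in P$ has a well-defined endpoint in $B$.

Define $\Gamma$ by joining $p$ to $p+\phi(e)$ for every edge $e$ at the endpoint of $p$. This graph is connected, and the endpoint map is a covering map onto the component of $o$. So $\Gamma$ has the same degree as $B$ and satisfies (1) and (3).

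To prove (2), let $p,p'\in P$ be at Hamming distance at most $g\rho$. Apply~\eqref{eq:sound} to the sum of two walks that represent them. The vector $z'$ has at most $\gamma$ edges, so it contains no cycle. It is therefore a path, possibly empty, between the endpoints of $p$ and $p'$. The lift of this path that starts at $p$ ends at $p+\phi(z')=p'$.
\end{proof}

\section{Compressing Sparse Vectors}\label{sec:compress}

It remains to prove Lemma~\ref{lm:compress}. Let $s=\lceil2^{C_1\sqrt L\log L}\rceil$ and $V=\F_2^s$. Call a set of linear maps on $V$ \emph{small} if its size is mild and each map has rank at most $L+O(L^{3/4}\log L)$. The core of the proof is a statement about linear maps alone.

\begin{lemma}\label{lm:linear}
Every small set $\mathcal Q$ is contained in a small set $\mathcal F$ with the following property. If $z$ is a vector on $V$ with $|\pi_*z|\le r\le2^L/(4s^5)$ for all $\pi\in\mathcal F$, then there is a vector $z'$ with $|z'|\le s^5r$ and $\pi_*z'=\pi_*z$ for all $\pi\in\mathcal F$. The implied constants for $\mathcal F$ depend only on those for $\mathcal Q$ and on $C_1$.
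\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lm:compress}]
For $\omega\in\Omega$, let $\hat\omega\in V$ list the values of all wires on input $\omega$, with unused coordinates set to zero. The vectors $\hat\omega$ are characterized by at most $s$ constraints, each on at most three bits. Each output $f_c(\omega)$, padded with zeros to length $s$, equals $\mathrm{pr}_c(\hat\omega)$ for a linear map $\mathrm{pr}_c:V\to V$.

Apply Lemma~\ref{lm:guv} with $u=\lceil L^{3/4}\rceil$, and with the least power of two that is at least $s2^uL^2$ as the number of maps. This gives a small family $(\theta_i)$ on $V$ with loss $\eps$. Let $\mathcal Q$ consist of all maps $\theta_i\circ\mathrm{pr}_c$, and of the maps
\[
x\mapsto(\theta_i(x),\text{ the bits of $x$ read by the constraint})
\]
for all $i$ and all constraints. Take $\mathcal F$ from Lemma~\ref{lm:linear}. The maps $\eta_j$ are $\omega\mapsto\pi(\hat\omega)$ for $\pi\in\mathcal F$. Choose a mild $M\ge4s^6$ that bounds $|\mathcal F|$ and such that $2^LM$ bounds the sizes of the ranges. Repeat maps so that there are exactly $M$ of them.

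Given $\zeta$, let $\hat\zeta$ be its pushforward to $V$, and let $z'$ be the vector that Lemma~\ref{lm:linear} provides for $\hat\zeta$. Fix a constraint, and let $A$ be the set of elements of $z'$ that violate it. No element of $\hat\zeta$ violates it. Comparing the pushforwards under the maps for this constraint gives $\theta_{i*}A=0$ for all $i$, so $A$ is empty. Hence $z'=\hat y$ for a vector $y$ on $\Omega$ with $|y|\le s^5r$, and $\eta_{j*}y=\eta_{j*}\zeta$ for all $j$.

The maps $\theta_i\circ\mathrm{pr}_c$ give $\theta_{i*}(Ty+T\zeta)=0$ for all $i$. Since $|Ty+T\zeta|\le s^6r+2^{L-1}\le2^L$, we conclude that $Ty=T\zeta$.
\end{proof}

\subsection{Lowering the dimension of a diagram}

A \emph{diagram} $\D$ is a finite directed acyclic graph whose nodes are quotient spaces of $V$, with repetitions allowed, in which an arc $V/N\to V/N'$ is permitted only if $N\subseteq N'$. Its \emph{size} $|\D|$ is the number of nodes and arcs. A \emph{solution of weight $r$} assigns to each node $W$ a vector $z_W$ on $W$ of weight at most $r$, so that $z_W$ pushes forward to $z_{W'}$ along every arc $W\to W'$. A solution of $\D$ \emph{induces} a solution of $\D'$ if each vector of the latter is the pushforward of a vector of the former under a quotient map.

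Apply Lemma~\ref{lm:guv} with input length $4L$ and $u=\lceil L^{1/4}\rceil$. Let the number $K$ of maps be the least power of two with $K\ge8L^42^u$. The loss is $1/(2L^2)$, and the output length is
\[
m_0=\lceil L/u\rceil\log K=L+O(L^{3/4}\log L)\le2L .
\]
We restrict these maps to inputs of length $2m_0$.

\begin{claim}\label{clm:step}
Suppose that all nodes of $\D$ have dimension at most $m$. Let $c$ be an integer with $m\ge m_0+6c$ and $2^c>4K^2|\D|$. Then there is a diagram $\D'$ of size at most $12K^2|\D|$ such that:
\begin{enumerate}
\item[(i)] all its nodes have dimension at most $m-c$, and they include all such nodes of $\D$;
\item[(ii)] every solution of $\D'$ of weight $r\le2^L/4$ is induced by a solution of $\D$ of weight $2r$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $p=\lceil c/m_0\rceil$. Lemma~\ref{lm:inter} gives $K$ linear maps $\F_2^{2pm_0}\to\F_2^{pm_0}$ with loss $\eps$. Restrict them to a subspace $V_0$ of dimension $pm_0+c\le m_0+2c$, and choose a $c$-dimensional subspace of each kernel. We get $K$ subspaces of $V_0$ whose quotient maps have loss $\eps$.

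Call a node \emph{large} if its dimension exceeds $m-c$. We keep all other nodes and the arcs between them. Each kept node is its own only \emph{piece}. We replace the large nodes one at a time, treating the head of an arc before its tail. A large node $W$ is replaced in three steps.

\begin{itemize}
\item \textbf{Step 1.} For each arc $W\to W'$ and each piece $Z$ of $W'$, choose a subspace $N_Z$ of the kernel of $W\to Z$ such that $W/N_Z$ has dimension $m-c$. Then $\dim N_Z\le c$. Add the node $W/N_Z$ and the arc $W/N_Z\to Z$.

\item \textbf{Step 2.} Let $I_1,I_2,I_3$ be disjoint index sets of size $K$. Choose independent uniformly random linear maps $\iota_1,\iota_2,\iota_3:V_0\to W$. Let $(N_i)_{i\in I_a}$ be the images under $\iota_a$ of the $K$ subspaces above. We require that each $\iota_a$ be injective modulo $N_j+N_l$ for all indices $j,l$, one from each of the other two classes. We also require that $\iota_1$ be injective modulo each $N_Z$.

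These are at most $4K^2|\D|$ requirements. Each asks that a uniformly random linear map from $V_0$ to a space of dimension at least $m-3c\ge m_0+3c$ be injective, which fails with probability at most $2^{-c}$. So we can fix maps that meet them all. Add the nodes $W/N_i$. For $i,j$ in different classes, add $W/(N_i+N_j)$ with arcs from $W/N_i$ and $W/N_j$. The \emph{pieces} of $W$ are the nodes $W/N_i$ with $i\in I_1$.

\item \textbf{Step 3.} For each $N_Z$ from Step 1 and each $i\in I_1$, add the node $W/(N_Z+N_i)$ with arcs from $W/N_Z$ and $W/N_i$.
\end{itemize}

The resulting diagram is acyclic and satisfies (i). Each old node contributes at most $12K^2$ to its size, and each old arc at most $5K^2$.

To prove (ii), we first check that the spaces $V_S=W/\sum_{i\in S}N_i$ form a restriction system. If $S$ is disjoint from $I_a$, then $\iota_a$ embeds $V_0$ in $V_S$, which gives (R1). For (R2), view the given elements $u_i$ as cosets in $W$. Take given indices $i,j,l$, one from each class. The subspaces $N_i,N_j,N_l$ are independent, so the cosets meet pairwise in single points $x_{ij},x_{il},x_{jl}$. The differences $x_{ij}-x_{il}$, $x_{il}-x_{jl}$ and $x_{jl}-x_{ij}$ lie in $N_i$, $N_l$ and $N_j$ and sum to zero, so they all vanish. Thus the three cosets have a common point. Any two of them determine it, so it is unchanged when we replace one index. It is therefore the same for all triples, which proves (R2).

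Now take a solution of $\D'$ of weight $r$. For every large node $W$, Lemma~\ref{lm:glue} gives a vector $z_W$ of weight at most $2r$ that pushes forward to the given vectors on all $W/N_i$.

Consider a node $W/N_Z$. By Step 3, its vector and the pushforward of $z_W$ have the same pushforwards to all $W/(N_Z+N_i)$ with $i\in I_1$. These maps have loss $\eps$, and the two vectors have total weight at most $3r$, so they are equal. Hence all new vectors are pushforwards of the vectors $z_W$.

It remains to check an arc $W\to W'$ with $W$ large. By what we just showed, the pushforward of $z_W$ to $W'$ agrees with $z_{W'}$ on every piece of $W'$. The maps from $W'$ to its pieces have loss $\eps$, and the two vectors have total weight at most $4r$. So they are equal.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:linear}]
Start from the diagram with the node $V$ and an arc from it to $V/\ker\pi$ for each $\pi\in\mathcal Q$. Set $m=s$. While $m-m_0$ exceeds a threshold $e_0\ge42$, apply Claim~\ref{clm:step} with $c=\lfloor(m-m_0)/6\rfloor$ and decrease $m$ by $c$. Each round multiplies $m-m_0$ by at most $6/7$, so there are at most $5\log s$ rounds.

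All diagrams have size at most $(2|\mathcal Q|+1)(12K^2)^{5\log s}$. This is mild, because $\log K=O(L^{1/4})$ and $\log s=O(\sqrt L\log L)$, and it does not depend on $e_0$. We can therefore choose $e_0=O(L^{3/4}\log L)$ so that, in every round, $2^c>4K^2|\D|$ and no node $V/\ker\pi$ with $\pi\in\mathcal Q$ is large.

Let $\mathcal F$ consist of the quotient maps onto the nodes of the last diagram. This set is small, and it contains $\mathcal Q$ once we identify $V/\ker\pi$ with the image of $\pi$. The vectors $\pi_*z$ form a solution of weight $r$ of the last diagram. Going back through the rounds, we find that it is induced by a solution of the first diagram of weight $2^{5\log s}r=s^5r$. Let $z'$ be the vector of that solution at the node $V$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AZ23} A.~Andoni and H.~Zhang. Sub-quadratic $(1+\epsilon)$-approximate Euclidean spanners, with applications. In \emph{FOCS}, 2023.

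\bibitem{AS98} S.~Arora and S.~Safra. Probabilistic checking of proofs: a new characterization of NP. \emph{J. ACM}, 45, 1998.

\bibitem{AGS12} G.~Arzhantseva, E.~Guentner and J.~\v Spakula. Coarse non-amenability and coarse embeddings. \emph{Geom. Funct. Anal.}, 22, 2012.

\bibitem{AS12} J.~Azzam and R.~Schul. How to take shortcuts in Euclidean space: making a given set into a short quasi-convex set. \emph{Proc. London Math. Soc.}, 105, 2012.

\bibitem{BGH15} B.~Barak, P.~Gopalan, J.~H{\aa}stad, R.~Meka, P.~Raghavendra and D.~Steurer. Making the long code shorter. \emph{SIAM J. Comput.}, 44, 2015.

\bibitem{BS06} E.~Ben-Sasson and M.~Sudan. Robust locally testable codes and products of codes. \emph{Random Struct. Algorithms}, 28, 2006.

\bibitem{BT22} S.~Bhore and C.~D. T\'oth. Euclidean Steiner spanners: light and sparse. \emph{SIAM J. Discrete Math.}, 36, 2022.

\bibitem{CKR04} G.~Calinescu, H.~Karloff and Y.~Rabani. Approximation algorithms for the 0-extension problem. \emph{SIAM J. Comput.}, 34, 2004.

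\bibitem{Che10} M.~Cheraghchi. \emph{Applications of Derandomization Theory in Coding}. PhD thesis, EPFL, 2010.

\bibitem{DM22} I.~Dinur and R.~Meshulam. Near coverings and cosystolic expansion. \emph{Arch. Math.}, 118, 2022.

\bibitem{FN22} A.~Filtser and O.~Neiman. Light spanners for high dimensional norms via stochastic decompositions. \emph{Algorithmica}, 84, 2022.

\bibitem{GVZ14} P.~Gopalan, S.~Vadhan and Y.~Zhou. Locally testable codes and Cayley graphs. In \emph{ITCS}, 2014.

\bibitem{GK23} R.~Gotlib and T.~Kaufman. List agreement expansion from coboundary expansion. In \emph{ITCS}, 2023.

\bibitem{GUV09} V.~Guruswami, C.~Umans and S.~Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. \emph{J. ACM}, 56(4), 2009.

\bibitem{HIS13} S.~Har-Peled, P.~Indyk and A.~Sidiropoulos. Euclidean spanners in high dimensions. In \emph{SODA}, 2013.

\bibitem{KP26} R.~Krauthgamer and N.~Petruschka. Towards lower bounds for geometric spanners in high dimension. arXiv:2608.08706, 2026.

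\bibitem{LS19} H.~Le and S.~Solomon. Truly optimal Euclidean spanners. In \emph{FOCS}, 2019.

\bibitem{LS20} H.~Le and S.~Solomon. Light Euclidean spanners with Steiner points. In \emph{ESA}, 2020. arXiv:2007.11636.

\bibitem{Mar82} G.~A. Margulis. Explicit constructions of graphs without short cycles and low density codes. \emph{Combinatorica}, 2, 1982.

\bibitem{Ost12} M.~I. Ostrovskii. Low-distortion embeddings of graphs with large girth. \emph{J. Funct. Anal.}, 262, 2012.

\bibitem{RR98} Y.~Rabinovich and R.~Raz. Lower bounds on the distortion of embedding finite metric spaces in graphs. \emph{Discrete Comput. Geom.}, 19, 1998.

\bibitem{Vid15} M.~Viderman. A combination of testability and decodability by tensor products. \emph{Random Struct. Algorithms}, 46, 2015.

\end{thebibliography}
\end{document}
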